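# Finite-time implosion of viscous compressible flows at high Mach number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two blow-up theorems for the compressible Navier–Stokes equations with constant viscosities. First, a three-dimensional isothermal gas implodes in finite time for all radial data satisfying a few explicit inequalities. The data have high Mach number, their density vanishes only at the origin, and they may be polynomials. No unstable modes have to be tuned. Second, the pressureless system, which is the high Mach number limit, blows up in every dimension $d\ge2$ from constant density and a smooth compactly supported velocity. Consequently, the known Mach-uniform estimates for small data are false for large data.

## 1. Introduction

We study
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\rho(\partial_tu+u\cdot\nabla u)+\nabla P(\rho)=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u, \tag{1.1}
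$$
with constants $\mu>0$ and $2\mu+d\lambda\ge0$. Put $\nu=2\mu+\lambda>0$. In the high Mach number limit, $P$ is replaced by $\varepsilon^2P$ and $\varepsilon\to0$. The limit is the pressureless system $P=0$.

### 1.1. Previous results

Ni and Zhang [16] justified this limit for small data in critical Besov spaces, with bounds uniform in $\varepsilon$ and in time. Global regularity for the pressureless system is known under various smallness conditions, by work of Danchin–Mucha–Tolksdorf [7], Danchin [6], Wang–Wu–Xu [18] and Xu–Zhong [20], among others.

To our knowledge, the large-data problem was open for every $d\ge2$, including the energy-critical dimension $d=2$. The explicit singular solutions in [21] have velocity linear in $x$. They grow at infinity and feel no viscous force.

With pressure and constant viscosities, two kinds of breakdown are known.

* Xin's nonexistence argument [19] applies to compactly supported densities. Du–Li–Zhang [8] extended it to isothermal flow in one dimension and to radial isothermal flow in two.
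* Merle–Raphaël–Rodnianski–Szeftel [15] constructed implosions in three dimensions. Together with the extensions [2, 3, 17], these results concern $P=\rho^\gamma$ with $1<\gamma<1+2/\sqrt3$. Gu–Huang [10] treat heat-conducting gases.

These implosions are perturbations of self-similar Euler profiles. The barotropic constructions select the data by a finite-codimension argument, and numerics indicate that the profiles are unstable even under radial perturbations [1]. Chen–Shkoller–Vicol [4] recently found radially stable implosions for the *inviscid* non-isentropic equations, with pressure vanishing at the origin. We know of no earlier stable implosion for (1.1), and no earlier implosion for (1.1) with $\gamma=1$.

### 1.2. New results

A flow is *radial* if $\rho=\rho(r,t)$ and $u=-g(r,t)\,x$, where $r=|x|$.

**Theorem A (isothermal implosion).** *There are absolute constants $B$ and $N$ with the following property. Let $\Omega\subset\mathbb R^3$ be a ball centred at $0$, let $P=c^2\rho$ with $c>0$, and impose $u=0$ on $\partial\Omega$. Let $\rho_0$ and $u_0=-g_0x$ be radial and smooth on $\overline\Omega$. Suppose that $\rho_0>0$ for $x\neq0$, that $u_0=0$ on $\partial\Omega$, and that the usual compatibility condition holds:*
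$$
\rho_0^{-1/2}\nabla(c^2\rho_0-\nu\operatorname{div}u_0)\in L^2 .
$$
*Assume the following.*

* **(A1)** *$g_0\ge0$ and $\nu\operatorname{div}u_0\le c^2\rho_0$ in $\Omega$.*
* **(A2)** *There is $r_*$, less than the radius of $\Omega$, with $c\int_0^{r_*}\rho_0\,dr=B\nu$. For $0<r\le r_*$,*
$$
N\int_0^r\rho_0(s)s^2\,ds\le r^3\rho_0(r),\qquad 2\nu\, r g_0'(r)\ge-c^2\rho_0(r).
$$
* **(A3)** *$r_*g_0(0)\ge Nc$.*

*Then the strong solution has lifespan $T^*\le1/g_0(0)$, and it implodes at the centre: there are radii $r(t)\to0$ as $t\uparrow T^*$ such that*
$$
\rho(r(t),t)\ge\frac{\nu}{c\,r(t)} .
$$

Condition (A2) makes $\rho_0$ vanish to high order at the origin. Condition (A3) says that the Mach number is large.

**Example (stability).** In the unit ball take $\nu=1$, $c=\varepsilon$, an integer $n\ge N$, and
$$
\rho_0=5n\varepsilon^{-2}(1+\varphi)\,r^{2n},\qquad g_0(r)=2n\int_r^1(1+\psi(s))\,s^{2n-1}\,ds .
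$$
Here $\varphi,\psi$ are *arbitrary* smooth radial functions with $|\varphi|,|\psi|\le\frac1{10}$. We have $2r|g_0'|\le4.4\,nr^{2n}\le\varepsilon^2\rho_0$ and $r_*\asymp\varepsilon^{1/(2n+1)}$. So all hypotheses hold for $\varepsilon\le\varepsilon_0(n)$, and every member of this family implodes. The choice $\varphi=\psi=0$ gives the polynomial data
$$
\rho_0=5n\varepsilon^{-2}|x|^{2n},\qquad u_0=-(1-|x|^{2n})\,x .
$$

At infinite Mach number no vacuum point is needed, and $d=2$ is allowed.

**Theorem B (pressureless blow-up).** *Let $d\ge2$. Let $P=0$, or more generally let $P\in C^\infty(0,\infty)$ with $P$ and $\rho P'$ bounded. Let $\rho_0>0$ and the vector field $v$ be radial, with $\rho_0-1,\ v\in C_c^\infty(\mathbb R^d)$. Suppose that*
$$
\int_{|x|<L}\rho_0\,v\cdot\frac{x}{|x|}\,dx<0\quad\text{for some }L>0 .
$$
*Then there is $C$ such that, for all large $A$, the smooth solution on $\mathbb R^d$ with data $(\rho_0,Av)$ has lifespan $T^*\le C/A$. Both $u$ and $1/\rho$ are bounded on $[0,T^*)$, and $\|\rho(t)\|_\infty\to\infty$ as $t\uparrow T^*$.*

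Theorem B covers strictly increasing laws such as $P=\rho/(1+\rho)$. To our knowledge, it is the first blow-up result for the unforced two-dimensional system (1.1) with smooth, localized data away from vacuum.

**Corollary C.** *Let $d\ge2$, and take data from Theorem B for $P=0$, with lifespan $T^*$. For any smooth pressure law $P$, let $(\rho^\varepsilon,u^\varepsilon)$ solve (1.1) with pressure $\varepsilon^2P$ and the same data, with lifespan $T_\varepsilon$. Then*
$$
\sup_{t<\min(T_\varepsilon,T^*)}\|\rho^\varepsilon(t)\|_\infty\longrightarrow\infty\qquad(\varepsilon\to0).
$$

Since $\dot B^{d/2}_{2,1}\subset L^\infty$, the smallness assumption in the uniform estimates of [16] cannot be removed in any dimension $d\ge2$.

We do not prove stability under non-radial perturbations. Theorem A uses both the linear pressure law and the vacuum point.

### 1.3. Method

For linear pressure, the effective velocity of Hoff [12] and Haspot [11] is explicit in mass coordinates. We show that a suitable derivative of it satisfies a scalar parabolic equation, (3.3), in which no density gradient appears.

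A barrier in the spirit of Friedman–McLeod [9] then shows that the stress near the centre exceeds the stress at the centre. Hence the harmonic mean radius of each small ball of fluid is concave in time, as in Levine's concavity method [13].

The region where this works shrinks to the origin, and some speed is lost in passing to smaller masses. The main point, Lemma 4, is that the barrier supplies a gain larger than this loss.

## 2. Radial flows

In Theorem A we replace $(\rho,u,t)$ by $(c\rho/\nu,u/c,ct)$, so that $\nu=c=1$. In Theorem B we rescale time and velocity so that $\nu=1$.

By uniqueness, radial data give radial solutions. Radial fields are curl-free, so the viscous term is $\nabla\operatorname{div}u=\Delta u$. Define the inward speed, the stress and the mass coordinate by
$$
U=rg,\qquad \sigma=P-\operatorname{div}u,\qquad m=\int_0^r\rho\,s^{d-1}ds .
$$
Unless stated otherwise, functions have arguments $(m,t)$. **A subscript $t$ always means the derivative at fixed $m$**, that is, the material derivative. The equations become
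$$
r_t=-U,\quad \partial_r=\rho r^{d-1}\partial_m,\quad U_t=r^{d-1}\sigma_m,\quad \sigma=P+U_r+(d-1)g=P+(\log\rho)_t . \tag{2.1}
$$
In particular,
$$
(Ur^{1-d})_t=\sigma_m+(d-1)U^2r^{-d}. \tag{2.2}
$$
Take the divergence of the acceleration $-\rho^{-1}\nabla\sigma$. Since $\nabla u$ is symmetric, this gives
$$
\sigma_t-\operatorname{div}(\rho^{-1}\nabla\sigma)=|\nabla u|^2-\rho P'\operatorname{div}u. \tag{2.3}
$$
Finally, set $w=U-\rho_r/\rho^2=U-r^{d-1}(\log\rho)_m$. By (2.1),
$$
w_t=\big((d-1)g+\rho P'\big)(U-w). \tag{2.4}
$$

The eigenvalues of $\nabla u$ are $\operatorname{div}u+(d-1)g$ and $-g$, the latter with multiplicity $d-1$. The mean of $\operatorname{div}u$ over $\{|x|<r\}$ is $-d\,g$.

## 3. Proof of Theorem A

Here $d=3$ and $P=\rho$.

### 3.1. Regularity

We use the local theory of Cho–Choe–Kim [5]. Fix $q\in(3,6)$. Under the compatibility condition there is a unique maximal strong solution. On each $[0,T]$ with $T<T^*$ it satisfies
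$$
\rho\in C_tW^{1,q},\quad u\in C_t(H^1_0\cap H^2)\cap L^2_tW^{2,q},\quad \partial_tu\in L^2_tH^1_0,\quad \sqrt\rho\,\partial_tu\in L^\infty_tL^2 .
$$
If $T^*<\infty$, then $\|\rho\|_{W^{1,q}}+\|u\|_{H^1}$ is unbounded on $[0,T^*)$.

Our constant $N$ will exceed $3$, so (A2) forces $\rho_0(0)=0$. On $[0,T]$ the flow is bi-Lipschitz and $\rho\asymp\rho_0$ along trajectories. Hence $0<\rho\le C_Tr^2$ for $r>0$.

Since $\sigma_r=\rho U_t$, Cauchy–Schwarz gives
$$
|\sigma(r_2)-\sigma(r_1)|\le\|\sqrt\rho\,U_t\|_{L^2}\Big(\int_{r_1}^{r_2}\rho s^{-2}ds\Big)^{1/2}\le C_T|r_2-r_1|^{1/2}.
$$
Thus $\sigma$ and $g$ are continuous up to the centre, and $\sigma(0,t)=3g(0,t)$.

Away from the centre, (2.4) shows that $\rho_m$ is Hölder continuous. So $U$ solves a locally uniformly parabolic equation with Hölder coefficients. By Schauder theory, $U\in C^{2,1}$ up to the wall for $t>0$, and there $\sigma_m=U_t/r^2=0$. Alternating (2.4) with interior Schauder estimates gives smoothness between the centre and the wall. This justifies the pointwise arguments below.

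### 3.2. Identities

Set
$$
\beta=\frac m{r^2},\qquad p=\frac m{r^3},\qquad \theta=\frac p\rho=m\,\partial_m\log r,
$$
$$
Q=r^2U+m,\qquad G=\frac Q{r^3}=g+p,\qquad E=r^3\sigma-3Q .
$$
The effective velocity is $-Gx$, and $G(0,t)=g(0,t)$. From (2.1),
$$
Q_r=r^2\sigma,\qquad G_r=E/r^4,\qquad E_m=r^3\sigma_m,\qquad Q_t=r^4\sigma_m-2r^3g^2. \tag{3.1}
$$

Write $\mathcal Lf=f_t-\rho r^4f_{mm}$. Since $\operatorname{div}u=\rho-\sigma$, equation (2.3) reads
$$
\mathcal L\sigma=4r\sigma_m+\rho(4g-\sigma)+(\sigma-2g)^2+2g^2. \tag{3.2}
$$
We also have $E_t=r^3\sigma_t-3r^3g\sigma-3Q_t$ and $\rho r^4E_{mm}=\rho r^7\sigma_{mm}+3r^4\sigma_m$. Combining these gives the key identity
$$
\boxed{\ \mathcal LE=-2rE_m+r^3(4g-\sigma)(\rho+3g-\sigma).\ } \tag{3.3}
$$
Direct differentiation gives
$$
\beta_t=2g\beta,\qquad \theta_t=(\rho+3g-\sigma)\theta=p+(3g-\sigma)\theta. \tag{3.4}
$$

Next let $\Lambda=\int_0^mr^{-2}dm'=\int_0^r\rho\,ds$ and $I=\int_0^mUr^{-2}dm'$. By (2.1) and (2.2),
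$$
\Lambda_t=2\int_0^mg\,r^{-2}dm',\qquad I_t=2\int_0^mU^2r^{-3}dm'+\sigma-\sigma(0,t). \tag{3.5}
$$
For $V=U+\Lambda$ we have $\sigma=V_r+2g$ and $rg_r=V_r-\rho-g$. Therefore
$$
V_t=\frac1\rho\Big(V_{rr}+\frac2rV_r-\frac{2g}r\Big)+\Lambda_t-\frac2r. \tag{3.6}
$$

Finally, define the harmonic mean radius $R$ and its speed $\bar U$ by
$$
Y=\int_0^m\frac{dm'}r,\qquad R=\frac mY,\qquad \bar U=-R_t=\frac{mI}{Y^2},\qquad \bar\beta=\frac m{R^2}.
$$
Then $\bar g:=\bar U/R=I/Y$ is a weighted average of $g$ over $[0,m]$. We have $\bar U_t=mY^{-2}(I_t-2I^2/Y)$, and Cauchy–Schwarz gives $I^2\le Y\int_0^mU^2r^{-3}dm'$. Hence
$$
\bar U_t\ge\frac{R^2}m\big(\sigma-\sigma(0,t)\big). \tag{3.7}
$$

### 3.3. The bootstrap assumptions

The absolute constant $B\ge100$ is fixed in Lemma 1. Put
$$
k=10^{-3}B^{-3/2},\qquad b=10^{-8}k^2,\qquad \omega(y)=\min(1,y/b)^{1/2}.
$$
Take $M$ sufficiently large in terms of $B$, and put
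$$
\kappa=kM,\qquad \delta=40B/M,\qquad N=M/b,\qquad \Phi=\kappa\int_0^m\sqrt\Lambda\,dm' .
$$
Define $X(t)$ by $\Lambda(X(t),t)=B$, and set $a(t)=\sqrt{X(t)/B}$. Thus $r(X(0),0)=r_*$.

Assume that, on some $[0,T]$ with $T<T^*$, the function $X$ is defined and the following hold:

* **(H1)** $\theta\le\delta$ for $0<m\le X$.
* **(H2)** $U\ge\frac12M\omega(\beta)$ for $0<m\le X$.
* **(H3)** $S:=\sigma+5B/a\ge0$ for $X/2\le m\le X$.
* **(H4)** $0<g(m',t)\le2g(m,t)$ for $0\le m'\le m\le X$.

**Immediate consequences.** By (3.5) and (H4), $X$ and $a$ are $C^1$ and nonincreasing. By (H1),
$$
(m'/m)^\delta\le r(m')/r(m)\le1\qquad(0<m'\le m\le X).
$$
So on $(0,X]$ the functions $\beta$ and $p$ increase with $m$, and
$$
\beta\le\Lambda\le\frac\beta{1-2\delta},\qquad (1-\delta)r\le R\le r,\qquad \beta\le B\Big(\frac r{r(X)}\Big)^{1/\delta-2}. \tag{3.8}
$$

Since $\beta\le B\omega(\beta)$, (H2) gives $p/g=\beta/U\le2B/M$. Also $p/\rho\le\delta$ and $\Phi\le\kappa\sqrt B\,m$. Hence
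$$
3p+\Phi/r^3\le\tfrac1{10}\min(g,\rho)\qquad(0<m\le X). \tag{3.9}
$$
For $X/4\le m\le X$, the same bounds and the identity $\rho r=\beta/\theta$ give
$$
0.99a\le r\le1.01a,\qquad U\ge M/2,\qquad 5B/a\le g/10,\qquad \rho a\ge B. \tag{3.10}
$$

**The initial time.** Let $A=g_0(0)$ and $m\le X(0)$. Assumption (A1) says $\sigma\ge0$. Assumption (A2) gives $\theta\le b/M$, so (3.8) holds, and
$$
E=r^3(\rho+rg_r)-3m\ge(N/2-3)\,m\ge\Phi\qquad(t=0). \tag{3.11}
$$
Thus $G$ is nondecreasing in $m$. By (A3), $p\le B/r_*\le A/10$, so $g\ge0.9\,G\ge0.9A$.

By (3.8), $r\ge r_*\sqrt{\beta/B}\ge r_*\sqrt{b/B}\,\omega(\beta)$. Since $N\sqrt{b/B}\ge10M$, it follows that
$$
U\ge9M\omega(\beta),\qquad \bar U\ge4M\omega(\bar\beta)\qquad(t=0). \tag{3.12}
$$
So (H1)–(H4) hold initially with room to spare. We now improve them on $[0,T]$.

### 3.4. The stress near the centre

**Lemma 1.** *For $m\le X/2$ we have $E\ge\Phi$. Consequently $G$ is nondecreasing in $m$ there, and*
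$$
\sigma\ge3G>0,\qquad \sigma-\sigma(0,t)\ge\Phi/r^3 .
$$

*Proof.* The consequences follow from $G_r=E/r^4$ and $\sigma=3G+E/r^3$. For the first claim put
$$
F=E-\Phi,\qquad \zeta=(2m/X-1)_+^3,\qquad H=(1-\zeta)F+\zeta a^3S .
$$
By (3.11) and (H3), $H\ge0$ at $t=0$, at $m=0$ and at $m=X$.

Suppose that the minimum of $H$ over $\{0\le m\le X(t),\ 0\le t\le T\}$ is negative. At a minimum point,
$$
H_m=0,\qquad \mathcal LH\le0,\qquad F<0,
$$
the last by (H3). All estimates below are made at this point.

From $F<0$ and (3.9) we get $\sigma\le3g+\frac1{10}\min(g,\rho)$. Thus
$$
4g-\sigma\ge0.9\,g,\qquad \rho+3g-\sigma\ge0.9\,\rho. \tag{3.13}
$$
By (H4) and (3.5), $\Lambda_t(m')\le4g(m)\Lambda(m')$ for $m'\le m$. Hence $\Phi_t\le2g\Phi\le0.2\,g\rho r^3$. Since $\Lambda\le2\beta=2\theta\rho r$, we also have
$$
2r\Phi_m-\rho r^4\Phi_{mm}=\frac{\kappa r}{2\sqrt\Lambda}(4\Lambda-\rho r)\le0 .
$$
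Together with (3.3) and (3.13), this yields
$$
\mathcal LF\ge-2rF_m+0.6\,g\rho r^3. \tag{3.14}
$$

If $m\le X/2$, then $\zeta$ vanishes with its first two derivatives. So $F_m=0$ and $\mathcal LH=\mathcal LF>0$, a contradiction.

Now let $X/2<m<X$. In the rest of this proof, $C$ denotes numerical constants independent of $B$ and $M$. By (H3), (3.9), (3.10) and (3.13), we have $|\sigma|\le4g$ and
$$
0\le a^3S\le a^3S-F\le Cga^3 .
$$
Moreover,
$$
|\zeta_m|\le\frac C{Ba^2},\qquad |\zeta_{mm}|\le\frac C{B^2a^4},\qquad 0\le\Phi_m\le\kappa\sqrt B\le\frac{ga}B .
$$
The condition $H_m=0$ says
$$
\big((1-\zeta)r^3+\zeta a^3\big)\sigma_m=(1-\zeta)\Phi_m-\zeta_m(a^3S-F).
$$
Therefore $a^3|\sigma_m|+|F_m|\le Cga/B$.

By (3.2), (3.13) and $a'\le0$,
$$
\mathcal L(a^3S)\ge a^3(4r\sigma_m+0.9\,g\rho)+3a^2a'S .
$$
Now expand:
$$
\mathcal LH=(1-\zeta)\mathcal LF+\zeta\mathcal L(a^3S)+(\zeta_t-\rho r^4\zeta_{mm})(a^3S-F)-2\rho r^4\zeta_m(a^3\sigma_m-F_m).
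$$
Since $\zeta_t\ge6\zeta|a'|/a$, we have $\zeta_t(a^3S-F)+3\zeta a^2a'S\ge0$. Using (3.14) and $\rho a\ge B$ for the remaining terms,
$$
\mathcal LH\ge\tfrac12g\rho a^3-CB^{-2}g\rho a^3-CB^{-1}ga^2\ge\big(\tfrac12-2CB^{-2}\big)g\rho a^3 .
$$
Fix $B$ so that the last bracket is positive. This is again a contradiction.

Thus $H\ge0$, and $H=F$ for $m\le X/2$. ∎

### 3.5. The outer fluid exerts little tension

**Lemma 2.** *For all $m\ge X/2$ we have $U\ge-\Lambda$ and $\sigma\ge-9\Lambda/(2a)$. In particular, $S\ge B/(2a)$ on $[X/2,X]$.*

*Proof.* We apply the minimum principle three times in the region
$$
\mathcal O=\{m\ge X(t)/2,\ 0\le t\le T\}.
$$
By (3.10), $\int_{X/4}^{X/2}r^{-2}dm\ge B/5$. So $I(X/2,t)\ge MB/10$. By (H4), throughout $\mathcal O$,
$$
2\int_0^mU^2r^{-3}dm'\ge\frac{MB}{10}\,g(0,t)>\sigma(0,t). \tag{3.15}
$$

*Step 1: $I\ge MB/10$ in $\mathcal O$.* This holds on the inner boundary, and at $t=0$ because $g_0\ge0$. At a lower minimum we would have $I_t\le0$, $I_m=0$ and $I_{mm}\ge0$. This is true even at the wall, where $I_m=U/r^2=0$.

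Hence $U=0$ and $U_r\ge0$ at that point, so $\sigma\ge0$. Then (3.5) and (3.15) give $I_t>0$, a contradiction.

Since also $I\ge0$ for $m\le X/2$, integration by parts gives, in $\mathcal O$,
$$
\Lambda_t=2\Big(\frac Ir+\int_0^r\frac I{s^2}\,ds\Big)\ge\frac{MB}{5\,r(X/2,t)}>\frac2r. \tag{3.16}
$$

*Step 2: $V\ge0$ in $\mathcal O$.* This holds initially, on the inner boundary and at the wall. At a negative minimum, $g<0$, $V_r=0$ and $V_{rr}\ge0$. Then (3.6) and (3.16) give $V_t>0$, a contradiction.

*Step 3: $\Sigma:=\sigma+9\Lambda/(2a)\ge0$ in $\mathcal O$.* This holds initially by (A1), and on the inner boundary by Lemma 1. At the wall $\Sigma_m>0$ for $t>0$, so no minimum lies there.

At a negative interior minimum, Step 2 gives $4g\ge-4\Lambda/(0.99a)>\sigma$. We also have $(\mathcal L-4r\partial_m)\Lambda=\Lambda_t-2/r$. By (3.2), (3.16) and $a'\le0$,
$$
(\mathcal L-4r\partial_m)\Sigma\ge\frac9{2a}\Big(\Lambda_t-\frac2r\Big)>0,
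$$
a contradiction. ∎

### 3.6. The mass stays in a thin shell

**Lemma 3.** *For $m\le X$ we have $\theta\le9(\beta+3b)/M\le0.9\,\delta$.*

*Proof.* Fix $m\le X(t)$. Then $m\le X(s)$ for all $s\le t$.

While $m\le X(s)/2$, Lemma 1 gives $3g-\sigma\le0$. During the remaining time, $3g-\sigma\le4g$ by (H3) and (3.10), and $\beta$ stays in $[B/3,B]$. Since $\beta_t=2g\beta$, we get $\int_0^t(3g-\sigma)_+ds\le2\log3$.

Next, $p=\beta_t/(2U)$, so (H2) gives
$$
\int_0^tp\,ds\le\int_0^{\beta(m,t)}\frac{dy}{M\omega(y)}\le\frac{\beta(m,t)+2b}M .
$$
Apply Gronwall's inequality to (3.4), using $\theta(m,0)\le b/M$. ∎

### 3.7. The collapse does not slow down

**Lemma 4.** *For $m\le X/2$ we have $\bar U_t\ge0$ and $\bar U\ge M\omega(\bar\beta)$.*

*Proof.* For $m'\le m$ we have $\Lambda(m')\ge m'/r(m)^2$. Hence $\Phi\ge\frac23\kappa m^{3/2}/r$. By (3.7), Lemma 1 and (3.8),
$$
\bar U_t\ge\frac{\kappa\sqrt m}{2R^2}.
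$$
Multiplying by $2\bar U>0$, we find that
$$
\bar U\ \text{ and }\ \bar U^2-\kappa\sqrt{\bar\beta}\ \text{ are nondecreasing in } t \text{ while } m\le X(t)/2. \tag{3.17}
$$

The lower bound on $\bar U$ is vacuous for $m>X(0)/2$. By induction, it suffices to prove it for the mass $m$, assuming it for the mass $64m$.

Fix $t$ with $m\le X(t)/2$. If $\bar\beta(m,0)\ge b$, the bound follows from (3.12) and (3.17). Otherwise, since $\bar U$ is monotone and $\omega=1$ on $[b,\infty)$, we may assume
$$
y:=\bar\beta(m,t)\le b .
$$
Put $\ell=R(m,t)$. If $R(m,0)\le4\ell$, then $\omega(y)\le4\omega(\bar\beta(m,0))$, and (3.12) again suffices. In the remaining case, choose $t_1<t_2<t$ with
$$
R(m,t_1)=4\ell,\qquad R(m,t_2)=2\ell .
$$

*The loss in passing from $64m$ to $m$.* We have $64m\le64b(1.01a(t))^2\le X(t)/2$. At time $t_1$, all masses up to $64m$ have $\beta\le4y\le4b$. By Lemma 3 they have
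$$
\theta\le\eta:=63b/M .
$$
Since $R(m)^{-1}=\int_0^1r(sm)^{-1}ds$, it follows that
$$
R(64m,t_1)\le64^\eta\cdot4\ell\le4\ell(1+5\eta),\qquad \bar\beta(64m,t_1)\ge3y .
$$
By the induction hypothesis and (3.17), $\bar U(64m,s)\ge M\omega(3y)$ for $s\in[t_1,t_2]$. Since $R$ increases with mass,
$$
2\ell=R(m,t_2)\le R(64m,t_2)\le4\ell(1+5\eta)-M\omega(3y)(t_2-t_1).
$$
Concavity of $R(m,\cdot)$ now gives
$$
\bar U(m,t_2)\ge\frac{2\ell}{t_2-t_1}\ge\frac{M\omega(3y)}{1+10\eta}.
$$

*The gain between $t_2$ and $t$.* Since $\bar\beta(m,t_2)=y/4$, (3.17) yields
$$
\bar U(m,t)^2\ge(1-20\eta)M^2\omega(3y)^2+\tfrac12\kappa\sqrt y .
$$
If $y\le b/3$, then $\omega(3y)^2=3\omega(y)^2$, and the claim follows. If $b/3\le y\le b$, the right side is at least
$$
M^2-1260\,bM+\tfrac12kM\sqrt{b/3}\ \ge\ M^2,
$$
because $k=10^4\sqrt b$. ∎

### 3.8. Closing the bootstrap

For $m\le X/2$, monotonicity of $G$ gives $\bar g\le G$. Hence $\bar U\le rG=U+\beta$. By Lemma 4 and (3.9),
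$$
U\ge(M-B)\,\omega(\beta),\qquad g(m')\le G(m)\le1.1\,g(m)\quad(m'\le m).
$$

For $X/2\le m'\le m\le X$, integrate $Q_r=r^2\sigma\ge-5Br^2/a$ and use (3.10). This gives
$$
(r^2U)(m)\ge(r^2U)(m')-Ba^2 .
$$
Therefore $U(m)\ge0.9\,U(m')$ and $g(m)\ge0.9\,g(m')$.

Finally, $\bar g=\bar U/R$ is nondecreasing in time. Letting $m\to0$ gives $g(0,t)\ge A$.

Thus (H2) holds with $0.8M$ in place of $M/2$. Assumption (H4) holds with $1.3$ in place of $2$, and $g\ge A/1.3$ on $[0,X]$. Lemmas 2 and 3 improve (H3) and (H1).

The improved bounds pass to limits in time. They also imply (H1)–(H4) slightly beyond $T$. Indeed, $X$ stays defined because $X(T)\le X(0)$ is less than the total mass. Continuity then settles everything except (H1) and (H2) near $m=0$:

* For (H1), the factor $\rho+3g-\sigma$ in (3.4) is bounded on compact time intervals.
* For (H2), $g$ stays bounded below near the centre, while $\omega(\beta)/r\to0$ uniformly as $m\to0$ by (3.8).

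Hence (H1)–(H4) and Lemmas 1–4 hold on all of $[0,T^*)$.

For $T<T^*$ and $m\le X(T)/2$, concavity gives
$$
0<R(m,T)\le R(m,0)\big(1-T\bar g(m,0)\big).
$$
Letting $m\to0$ proves $T^*\le1/A$.

### 3.9. The singularity is an implosion at the centre

We claim that $a(t)\to0$ as $t\uparrow T^*$. Suppose instead that $a\ge a_*>0$. Below, $C$ is independent of $t<T^*$.

For $m\ge X/2$ we have $r\ge0.99a_*$, so $\Lambda\le C$ everywhere. By (3.1), $Q_t\le r^4(\rho Q_m)_m$, and $Q$ is constant at the centre and at the wall. The maximum principle gives $Q\le C$. With Lemma 2, this bounds $|U|$ and $|g|$ for $m\ge X/2$. By (H4), they are bounded everywhere.

It follows that $|I|\le C$ and $\sigma(0,t)\le C$. Integrating (3.5) gives $\int_0^t\sigma\,ds\le C$. By (2.1), $\rho(m,t)\le C\rho(m,0)$.

The coefficient in (2.4) is now bounded, so $|w(m,t)|\le C(1+|w(m,0)|)$. Therefore
$$
|\rho_r|=\rho^2|U-w|\le C\rho_0^2\big(1+|\rho_0'|/\rho_0^2\big)\le C,
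$$
where $\rho_0$ is evaluated at the initial position of the particle.

In Eulerian variables, $\partial_t\sigma=-\operatorname{div}(\rho u+\partial_tu)$ and $\nabla\sigma=-\rho\dot u$, where $\dot u=\partial_tu+u\cdot\nabla u$. Hence
$$
\frac12\frac d{dt}\int_\Omega\sigma^2=-\int_\Omega\rho\dot u\cdot(\dot u+\rho u-u\cdot\nabla u)\le C+C\|\nabla u\|_2^2 .
$$
Since $\|\nabla u\|_2=\|\operatorname{div}u\|_2\le\|\sigma\|_2+C$, Gronwall's inequality bounds $\|u\|_{H^1}$. This contradicts the continuation criterion in §3.1.

So $a(t)\to0$. By (3.10), the radius $r(X(t),t)$ tends to zero, and $\rho r\ge1$ there. Undoing the scaling proves Theorem A. ∎

## 4. Proofs of Theorem B and Corollary C

We use three classical facts from the $H^s$ energy method away from vacuum (see, for example, [14]).

1. There is a unique maximal solution with $(\rho-1,u)\in C([0,T^*);H^s)$ for all $s$, and with $\rho$ bounded below on compact time intervals.
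2. It continues as long as $\rho$, $1/\rho$, $\nabla\rho$ and $\nabla u$ are bounded. Under these bounds, the Moser inequalities make the $H^s$ energy estimate linear.
3. On compact subintervals of $[0,T^*)$, it depends continuously on a coefficient multiplying the pressure.

### 4.1. Maximum principles

Let $|P|,|\rho P'|\le P_*$, and put $\Gamma=\|\operatorname{div}u_0\|_\infty+(d+2)P_*$. We claim that
$$
\operatorname{div}u\le\Gamma,\qquad \sup\max(|U|,|w|)(t)\le e^{3\Gamma t}\sup\max(|U|,|w|)(0). \tag{4.1}
$$

Initially and at spatial infinity, $\sigma\ge P_*-\Gamma$. At a lower minimum, $D=\operatorname{div}u$ would exceed $dP_*$. The right side of (2.3) would then be at least $D^2/d-P_*D>0$, which is impossible. This proves the first bound, and hence $g\ge-\Gamma/d$.

For the second bound, note that
$$
U_t=\frac1\rho\Big(U_{rr}+\frac{d-1}rU_r-\frac{d-1}{r^2}U\Big)+\rho P'(U-w).
$$
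Both $U$ and $w$ vanish at the centre and at infinity. Suppose that $e^{-3\Gamma t}\max(|U|,|w|)$ attains a positive maximum over a slab $[0,T]$ at a positive time.

* If $|U|$ attains it, then $|U|_t\le2P_*|U|$.
* If $|w|$ attains it, then (2.4) gives $|w|_t\le2(\Gamma+P_*)|w|$.

Both rates are less than $3\Gamma$, a contradiction. This proves (4.1).

### 4.2. Inward momentum, and the case $d\ge3$

Let $X$ now be the fixed mass coordinate of the initial radius $L$. By hypothesis, $\int_0^XU(m,0)\,dm=jA$, where $j>0$ is independent of $A$. Put
$$
T_0=\frac{4LX}{jA},\qquad T_1=T_0+\frac{32X}A,
$$
and suppose that $T^*>T_1$. In §§4.2–4.3, constants are independent of $A\ge1$.

Write $h(m,t)=\log\big(\rho(m,t)/\rho(m,0)\big)$. Since $\Gamma T_1\le C$, (4.1) gives, for $m\le X$ and $t\le t'\le T_1$,
$$
\sigma\ge-CA,\qquad |U|\le CA,\qquad r\le C,\qquad h(m,t')\ge h(m,t)-C. \tag{4.2}
$$

If $d\ge3$, take $\phi\equiv1$. If $d=2$, take a smooth $\phi(r)$ that vanishes near $0$, equals $1$ for $r\ge\epsilon$, and satisfies $0\le\phi'\le2/\epsilon$. Define
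$$
\mathcal I(t)=\int_0^XU\phi(r)\,dm .
$$
For small $\epsilon$, independently of $A$, we have $\mathcal I(0)\ge\frac34jA$.

Put $\chi=\phi'+(d-1)\phi/r$. Two integrations by parts in (2.1) give
$$
\mathcal I'+\int_0^XU^2\phi'\,dm=\Big[r^{d-1}(\phi\sigma-\chi U)\Big]_{m=X}+\int_0^{r(X,t)}(\chi'U-\chi P)\,r^{d-1}dr\ \ge\ -C_\phi A .
$$
The last step uses (4.2). For $\phi\equiv1$, the weight $r^{d-3}$ is integrable because $d\ge3$.

Since $U=-r_t$ and $0\le\phi\le1$, we have $\int_0^{T_0}\mathcal I\,dt\le LX$. So $\mathcal I\le jA/4$ at some time in $[0,T_0]$. Therefore
$$
\int_0^{T_0}\!\!\int_0^XU^2\phi'\,dm\,dt\ge\tfrac12jA-C_\phi. \tag{4.3}
$$
For $d\ge3$ the left side is zero, which is a contradiction for large $A$.

### 4.3. The case $d=2$

Define
$$
K(m,t)=\int_0^t\!\!\int_m^Xg^2\,dm'\,ds,\qquad J(m,t)=\int_m^Xg\,dm' .
$$
The function $K$ is nondecreasing in $t$ and nonincreasing in $m$, and $J^2\le XK_t$.

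By (2.2), $g_t=g^2+\sigma_m$. Integrate over $[m,X]\times[0,t]$. Using $\sigma=P+h_t$, (4.2) and $|J(m,0)|\le CA$, we obtain
$$
h(m,t')\ge K(m,t)-J(m,t)-C_1A\qquad(t\le t'\le T_1). \tag{4.4}
$$
Here $C_1\ge1$ is independent of $\epsilon$.

Put $m_0=\epsilon^2$. The masses $m\le m_0$ contribute at most $C\epsilon A$ to (4.3), and $U^2\phi'\le2\epsilon g^2$ everywhere. Choosing first $\epsilon$ small and then $A$ large gives
$$
K(m_0,T_0)\ge K_0:=\frac{jA}{8\epsilon}\ge4C_1A .
$$
Define
$$
m_n=2^{-n}m_0,\qquad K_n=2^nK_0,\qquad t_0=T_0,\qquad t_{n+1}=t_n+16X/K_n .
$$
All $t_n$ are at most $T_1$. We prove by induction that $K(m_n,t_n)\ge K_n$.

Assume this for $n$, and fix $m\le m_n$. At some time in $[t_n,t_{n+1}]$ we have $J(m,t)\le K(m,t)/4$. Otherwise $K_t>K^2/(16X)$ on that interval, and $1/K$ would become negative. By (4.4),
$$
h(m,t_{n+1})\ge K_n/2\qquad\text{for every }m\le m_n .
$$
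Since $r^2=2\int_0^m\rho^{-1}dm'$, it follows that $r(m,t_{n+1})\le e^{-K_n/4}r(m,0)$. Equivalently,
$$
\int_0^{t_{n+1}}g(m,s)\,ds\ge K_n/4 .
$$
Apply Cauchy–Schwarz in time and integrate over $[m_{n+1},m_n]$:
$$
K(m_{n+1},t_{n+1})\ge2^{-n-1}m_0\,\frac{K_n^2}{16T_1}=\frac{m_0K_0}{32T_1}\,K_n\ge2K_n .
$$
The last inequality holds for large $A$, because $K_0/T_1$ is a constant multiple of $A^2$.

This completes the induction and shows $K(0,T_1)=\infty$. But $g$ is bounded on $[0,T_1]$ if $T_1<T^*$. Hence $T^*\le T_1=C/A$ in every dimension $d\ge2$.

### 4.4. The density blows up

By (4.1), the quantities $u$, $1/\rho$ and $\rho_r/\rho^2=U-w$ are bounded on $[0,T^*)$. Suppose also that $\rho\le\bar\rho$ there. Then $\nabla\rho$ is bounded.

Put $Z=\sigma+\bar\rho|u|^2$. The acceleration equals $\rho^{-1}(\Delta u-\nabla P)$, so (2.3) gives
$$
Z_t-\operatorname{div}(\rho^{-1}\nabla Z)\le(1-2\bar\rho/\rho)|\nabla u|^2+C(1+|\nabla u|)\le C .
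$$
By the maximum principle, $\sigma$ is bounded above. Together with (4.1), this bounds $\operatorname{div}u$, hence $g$, hence $\nabla u$. The solution would then continue past $T^*$, a contradiction.

So $\rho$ is unbounded. By (4.1), $e^{\Gamma t}\|\rho(t)\|_\infty$ is nondecreasing, and therefore $\|\rho(t)\|_\infty\to\infty$. This proves Theorem B. ∎

*Proof of Corollary C.* Fix $T<T^*$. By continuous dependence, $T_\varepsilon>T$ for small $\varepsilon$, and $\rho^\varepsilon(T)\to\rho(T)$ uniformly. So the lower limit of the supremum in the corollary is at least $\|\rho(T)\|_\infty$. Let $T\uparrow T^*$. ∎
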